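\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}
\title{Connected components of the space of commuting homeomorphisms of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the space of actions of $\Z^2$ on the two-sphere by orientation preserving homeomorphisms has infinitely many connected components, although these actions define only two sphere bundles over the torus. The new deformation invariant is the absolute value of the \emph{Euler number} at a common fixed point. We describe all the actions for which it is non-zero: they come from torus homeomorphisms homotopic to a power of a Dehn twist. Each positive value corresponds to exactly one component, and this component contains no $C^1$ action.
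\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Spaces of commuting homeomorphisms}
Two commuting homeomorphisms of a closed manifold $M$ define an action of $\Z^2$, hence a foliated $M$-bundle over the torus. The isomorphism type of the underlying bundle is locally constant on the space of actions. This leads to two basic questions.
\begin{enumerate}
\item If two actions define isomorphic bundles, are they in the same connected component?
\item Can every action be approximated by differentiable actions, or at least deformed to one?
\end{enumerate}
Connectedness questions of this kind go back to Rosenberg, in the case of the circle. The aim of this paper is to answer both questions for homeomorphisms of the sphere $\Sph^2$.

\subsection*{The circle and the interval}
In dimension one, and for orientation preserving actions, both answers are positive. Parkhe \cite{Parkhe} shows that every action of $\Z^d$ by homeomorphisms is conjugate to a $C^1$ action, and Navas \cite{Navas} shows that the space of $C^1$ actions is path connected. For higher regularity, see Bonatti and Eynard-Bontemps \cite{BE}. Components which are not distinguished by the bundle do exist on the circle, but for surface groups of higher genus (Mann \cite{Mann}).

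\subsection*{The sphere and the Euler number}
Denote by $\CC$ the space of pairs of commuting orientation preserving homeomorphisms of $\Sph^2$. There are two oriented sphere bundles over the torus. They are distinguished by an invariant with values in $\Z/2\Z$, used by Handel \cite{Handel} and by Franks, Handel and Parwani \cite{FHP} in their work on common fixed points. To our knowledge, it was the only known obstruction to deforming one element of $\CC$ into another.

A common fixed point $p$ carries an integer $\eu(p)$, its \emph{Euler number}. It measures the failure of the two maps to commute once they are lifted to the universal cover of a punctured neighborhood of $p$. The closest work to ours is that of Calegari \cite{Calegari}, who studies this number at infinity for actions on the plane. He proves that it vanishes for $C^1$ actions of $\Z^2$, and presents examples of Bestvina showing that it takes every value for actions by homeomorphisms.

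For $(f,g)\in\CC$, we set $N(f,g)=|\eu(p)|$ if there is a common fixed point $p$ (the choice of $p$ does not matter), and $N(f,g)=0$ otherwise. Since a perturbation may destroy fixed points, there is no obvious reason for $N$ to be continuous. We prove the following.

\begin{theorem*}\textup{\textbf{\ref{theo:components}}}
The function $N$ is locally constant on $\CC$. For every $n\geq 1$, the set $\CC_n=N^{-1}(n)$ is a connected component of $\CC$, and it is path connected.
\end{theorem*}

The bundle is trivial on $\CC_n$ for every even $n\geq2$, and $N$ vanishes on pairs of $C^1$ diffeomorphisms. Hence both questions have a negative answer on the sphere.

\subsection*{A description of the actions with non-zero Euler number}
The previous theorem rests on a rigidity result. The quotient of $\C^*$ by $z\mapsto z/2$ is a torus. A homeomorphism of this torus which is homotopic to the $n$-th power of the Dehn twist along the unit circle lifts to a homeomorphism $G$ of the sphere commuting with $z\mapsto z/2$. We call $(z/2,G)$ a \emph{twist pair of degree $n$}. Bestvina's examples are of this kind, and we show that twist pairs account for all actions with non-zero Euler number.

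\begin{theorem*}\textup{\textbf{\ref{theo:classification}}}
Let $(f,g)\in\CC$ have a common fixed point $p$ with $\eu(p)=n\neq0$. After a change of basis of $\Z^2$, the pair $(f,g)$ is conjugate to a twist pair of degree $n$, by an orientation preserving homeomorphism which sends $p$ to $0$.
\end{theorem*}

Section \ref{section:tools} contains definitions and examples. Section \ref{section:results} states the results and their consequences. The proofs occupy sections \ref{section:sink} to \ref{section:components}.

\section{First tools}\label{section:tools}

We identify $\Sph^2$ with $\C\cup\{\infty\}$. The group $\Homeo_+(\Sph^2)$ has the topology of uniform convergence. It is homotopy equivalent to $SO(3)$ (Kneser \cite{Kneser}), and in particular it is path connected.

Let $(f,g)\in\CC$. For $a=(i,j)\in\Z^2$ we write $h^a=f^ig^j$. A \emph{change of basis} replaces $(f,g)$ by $(h^a,h^b)$, where $\det(a,b)=1$. Each change of basis is a homeomorphism of $\CC$.

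We use the universal covering $\R^2\to\C^*$ given by $(r,\theta)\mapsto 2^re^{2\pi i\theta}$, and its deck transformation $T(r,\theta)=(r,\theta+1)$. The \emph{angular displacement} of a lifted map $\tilde k$ is the function $\theta\circ\tilde k-\theta$.

\subsection{The Euler number of a common fixed point}
Let $p$ be a common fixed point of $(f,g)\in\CC$. Choose an orientation preserving coordinate in which $p=0$. Above a small punctured disk centered at $0$, the maps $f$ and $g$ have lifts $\tilde f$ and $\tilde g$, which commute with $T$. The maps $\tilde f\tilde g$ and $\tilde g\tilde f$ lift the same germ.

\begin{definition}[Euler number]
The \emph{Euler number} $\eu(p)$ is the integer $n$ such that $\tilde f\tilde g=T^n\tilde g\tilde f$ above a punctured neighborhood of $p$.
\end{definition}

It depends neither on the lifts nor on the coordinate. If $q$ is another common fixed point, we may take $q=\infty$, and the lifts are then defined on the whole of $\R^2$. Since $T$ turns negatively around $\infty$, we have
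$$\eu(q)=-\eu(p).$$
Hence $N$ is well defined, and \emph{a pair with $N\neq0$ has at most two common fixed points.}

\subsection{Lattice loops}
A \emph{lattice loop} of length $\ell$ is a sequence $a_0,a_1,\dots,a_\ell=a_0$ in $\Z^2$ such that $|a_i-a_{i-1}|=1$ for every $i$. Each map $k_i=h^{a_i-a_{i-1}}$ is one of $f^{\pm1},g^{\pm1}$. Let $\tilde k_i$ be the corresponding map among $\tilde f^{\pm1},\tilde g^{\pm1}$. Pushing a loop across a unit square changes the product of the $\tilde k_i$ by $T^{\pm n}$, where $n=\eu(p)$. Hence, if $\mathcal A$ is the signed area enclosed by the loop,
\begin{equation}\label{eq:area}
\tilde k_\ell\cdots\tilde k_1=T^{\pm n\mathcal A}
\end{equation}
above a punctured neighborhood of $p$. Likewise, the pair $(h^a,h^b)$ has Euler number $n\det(a,b)$ at $p$. In particular, changes of basis preserve $N$.

The following lemma is a standard use of \eqref{eq:area}; compare \cite{Calegari}.

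\begin{lemma}\label{lemma:vanishing}
Let $p$ be a common fixed point of $(f,g)\in\CC$. Then $\eu(p)=0$ in each of the following cases:
\begin{enumerate}
\item $f$ and $g$ are differentiable at $p$ with invertible derivatives, or are both piecewise linear near $p$;
\item There is another common fixed point $q$, and a non-empty compact set $K\subset\Sph^2-\{p,q\}$ invariant under $f$ and $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $p=0$, using a conical chart in the piecewise linear case. In case $(1)$, let $k$ be one of $f^{\pm1},g^{\pm1}$. On each radius of a small enough disk, the argument of $k(z)/z$ varies by less than half a turn. Hence the angular displacements of the four lifts are bounded near $0$ by a constant $M$. Apply \eqref{eq:area} to the boundary of a square of side $m$, at a point close enough to $0$. We get $m^2|n|\leq4mM$ for every $m$, so $n=0$.

In case $(2)$, take $q=\infty$. Then \eqref{eq:area} holds on $\R^2$, and the angular displacements are bounded above $K$. The same argument applies at a point of $K$.
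\end{proof}

\subsection{Examples: spiral pairs and twist pairs}

\noindent\textbf{Example A.} A \emph{spiral map} is a homeomorphism of $\Sph^2$ which fixes $0$ and $\infty$ and has a lift of the form
$$(r,\theta)\mapsto(r+\alpha,\ \theta+\beta r+\tau).$$
Spiral maps form a group. Let $f$ and $g$ have parameters $(\alpha,\beta,\tau)$ and $(\alpha',\beta',\tau')$. If $\alpha'\beta-\alpha\beta'$ is an integer $n$, then $\tilde f\tilde g=T^n\tilde g\tilde f$, so $(f,g)\in\CC$ and $\eu(0)=n$. We call $(f,g)$ a \emph{spiral pair of degree $n$}. For $n\neq0$ the parameters range over a copy of $SL_2(\R)\times\R^2$. Hence the spiral pairs of degree $n$ form a path connected set.

The simplest one is
$$f_0(z)=z/2,\qquad g_n(z)=z\,e^{2\pi in\log_2|z|}.$$
The commutators of $g_n$ with the maps $z\mapsto2^{-t}z$, $t\in[0,1]$, form a loop of rotations making $|n|$ full turns. Its class in $\pi_1(\Homeo_+(\Sph^2))=\Z/2\Z$ is the invariant which classifies the associated bundle. Thus this bundle is trivial if and only if $n$ is even.

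\medskip
\noindent\textbf{Example B.} The torus $\C^*/\langle f_0\rangle$ is $\R^2/\Z^2$ in the coordinates $(r,\theta)$. Take a homeomorphism of this torus homotopic to $(r,\theta)\mapsto(r,\theta+nr)$, and a lift $\tilde G$ of it to $\R^2$. Setting $\tilde f_0(r,\theta)=(r-1,\theta)$, we have
\begin{equation}\label{eq:twist}
\tilde GT=T\tilde G,\qquad\tilde f_0\tilde G=T^n\tilde G\tilde f_0.
\end{equation}
Moreover $\tilde G$ changes $r$ by a bounded amount. It therefore induces a homeomorphism $G$ of $\Sph^2$ which commutes with $f_0$, and $\eu(0)=n$. The pairs $(f_0,G)$ obtained in this way are the \emph{twist pairs of degree $n$}.

Conversely, let $G\in\Homeo_+(\Sph^2)$ commute with $f_0$. Then $G$ fixes $0$ and $\infty$, and its lifts satisfy \eqref{eq:twist} with $n=\eu(0)$. So $(f_0,G)$ is a twist pair of degree $n$.

\section{Description of the results}\label{section:results}

\subsection{Existence of a sink (section \ref{section:sink})}

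\begin{definition}[Sink]
A fixed point $p$ of a homeomorphism $h$ is a \emph{sink} if it lies in a Jordan domain $Z$ such that $h(\overline Z)\subset Z$ and $\bigcap_{m\geq0}h^m(\overline Z)=\{p\}$. Its \emph{basin} is the open set $\bigcup_{m\geq0}h^{-m}(Z)$ of points whose forward orbit tends to $p$.
\end{definition}

The basin is invariant under every homeomorphism which fixes $p$ and commutes with $h$. The main step of the paper is the following local statement.

\begin{theorem}\label{theo:sink}
Let $(f,g)\in\CC$ have a common fixed point $p$ with $\eu(p)\neq0$. Then $p$ is a sink of $h^a$ for some $a\in\Z^2$.
\end{theorem}

\subsection{Classification (sections \ref{section:linking} and \ref{section:classification})}
In section \ref{section:linking} we prove an identity between linking functions, which produces common fixed points. Combined with theorem \ref{theo:sink}, it gives the global picture.

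\begin{theorem}\label{theo:classification}
Let $(f,g)\in\CC$ have a common fixed point $p$ with $\eu(p)=n\neq0$. After a change of basis of $\Z^2$, the pair $(f,g)$ is conjugate to a twist pair of degree $n$, by an orientation preserving homeomorphism which sends $p$ to $0$.
\end{theorem}

An orientation preserving action of $\Z^2$ on the plane extends to the sphere, and its Euler number is $\eu(\infty)$ up to sign. Thus theorem \ref{theo:classification} also describes all the planar actions with non-zero Euler number. In particular:

\begin{corollary}
An orientation preserving action of $\Z^2$ on the plane with non-zero Euler number has exactly one common fixed point in the plane.
\end{corollary}

By lemma \ref{lemma:vanishing}, such an action is neither $C^1$ nor piecewise linear. The $C^1$ case of this last assertion is theorem D of \cite{Calegari}.

\subsection{Connected components (section \ref{section:components})}

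\begin{theorem}\label{theo:components}
The function $N$ is locally constant on $\CC$. For every $n\geq 1$, the set $\CC_n=N^{-1}(n)$ is a connected component of $\CC$, and it is path connected.
\end{theorem}

Together with example A and lemma \ref{lemma:vanishing}, this answers the two questions of the introduction.

\begin{corollary}
Each of the two oriented sphere bundles over the torus is realized by infinitely many connected components of $\CC$.
\end{corollary}

\begin{corollary}
For $n\geq1$, no element of $\CC_n$ is a uniform limit of pairs of commuting $C^1$ diffeomorphisms, or can be deformed within $\CC$ to such a pair. The same holds for pairs of commuting piecewise linear homeomorphisms.
\end{corollary}

For $d\geq2$, restriction to the first two generators maps the space of actions of $\Z^d$ continuously onto $\CC$. So this space has infinitely many components as well.

We do not determine the components of $N^{-1}(0)$. In particular, our results do not decide the analogous connectedness question for commuting diffeomorphisms of the sphere.

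\section{Existence of a sink}\label{section:sink}

In this section $p=0$ and $n=\eu(p)\neq0$. The \emph{generators} are the four maps $f^{\pm1},g^{\pm1}$.

Choose a closed round disk $V$ centered at $0$ whose images under the generators avoid $\infty$. The generators then lift above $V-\{0\}$. Let $\eta>0$ be the smallest modulus of a point of $k(\partial V)$, over all generators $k$. Choose an open round disk $D$ centered at $0$, with closure in the interior of $V$, such that $k(\overline D)\subset\{|z|<\eta\}$ for every generator $k$. For $Y\subset D$, we write $\rad(Y)=\sup_{z\in Y}|z|$.

\subsection{An isoperimetric inequality}
The angular displacements of the generators need not be bounded near $0$. The next lemma bounds instead the rotation of a whole Jordan curve around $0$. The bound only requires \emph{one} point of the curve to be far from $0$.

\begin{lemma}\label{lemma:iso}
There is a non-increasing function $M:(0,\infty)\to(0,\infty)$ with the following property. Let $Z$ be a Jordan domain containing $0$, and let $a_0,\dots,a_\ell$ be a lattice loop of signed area $\mathcal A$ such that $h^{a_i}(Z)\subset D$ for every $i$. Then
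$$|n\mathcal A|\leq\sum_{i=0}^{\ell-1}M\big(\rad h^{a_i}(Z)\big).$$
\end{lemma}

\begin{proof}
Let $M(\delta)$ be the least integer $M\geq2$ such that the angular displacements of the lifted generators are at most $M-2$ in absolute value above the compact set $V\cap\{|z|\geq\delta\}$.

Set $Y_i=h^{a_i}(Z)$ and $k_i=h^{a_i-a_{i-1}}$. The preimage of $\partial Y_i$ in $\R^2$ is a $T$-invariant topological line $L_i$. Choose a homeomorphism $\gamma_0:\R\to L_0$ with $\gamma_0(s+1)=T\gamma_0(s)$, and parametrize $L_i$ by $\gamma_i=\tilde k_i\gamma_{i-1}$. The product $\tilde k_\ell\cdots\tilde k_1$ lifts the identity on the preimage of $\overline{Y_0}-\{0\}$, which is connected. So \eqref{eq:area} holds on this whole set, and $\gamma_\ell=T^{\pm n\mathcal A}\gamma_0$.

For each $i$, choose a point $y_i\in L_i$ at which $r$ is maximal, with $\theta(y_i)\in[0,1)$ and $y_\ell=y_0$. Write $y_i=\gamma_i(s_i)$. Then $|s_\ell-s_0|=|n\mathcal A|$, and it is enough to prove the following.

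\medskip
\noindent\textbf{Claim.} We have $|s_i-s_{i-1}|\leq M$, where $M=M(\rad Y_{i-1})$.

\medskip
Let $\sigma$ be the segment, at constant $\theta$, which goes from $y_{i-1}$ to the preimage of $\partial V$. Apart from its initial point, it projects outside $\overline{Y_{i-1}}$. The path $\tilde k_i\sigma$ therefore has the following properties:
\begin{itemize}
\item It starts at $\gamma_i(s_{i-1})$, and otherwise projects outside $\overline{Y_i}$;
\item It stays in the strip $|\theta|<M-1$;
\item Its final point projects to a point of modulus at least $\eta>\rad Y_i$.
\end{itemize}
Extend it to a path $\lambda$ by letting $r$ tend to $+\infty$ at constant $\theta$.

Let $X$ be the preimage of $\C-Y_i$. It is a closed topological half-plane with boundary $L_i$, and it contains $\lambda$. Consider the two half-lines, at constant $\theta$, going from $T^{-M}y_i$ and $T^My_i$ to $r=+\infty$. They lie in $X$, meet $L_i$ only at their initial points, and are disjoint from $\lambda$. They cut $X$ into three pieces. The middle piece is the only one adjacent to both half-lines, and it meets $L_i$ between $\gamma_i(s_i-M)$ and $\gamma_i(s_i+M)$.

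A point of $\lambda$ with large $r$ lies on a segment, at constant $r$, which joins the two half-lines inside $X$. So this point is in the middle piece. By connectedness, the initial point $\gamma_i(s_{i-1})$ of $\lambda$ is in the middle piece too. This proves the claim.
\end{proof}

\subsection{Escape directions}

\begin{definition}[Escape direction]
A unit vector $u\in\R^2$ is an \emph{escape direction} if, for every finite set $E\subset\{a\in\Z^2:a\cdot u<0\}$, there is a connected open neighborhood $Y$ of $0$ in $\Sph^2$ such that
$$Y\not\subset D,\qquad h^a(Y)\subset D\quad\text{for every }a\in E.$$
We denote by $\E$ the set of escape directions.
\end{definition}

The set $\E$ is closed, since the condition on $E$ is open in $u$. The definition is modelled on the non-expansive directions of Boyle and Lind \cite{BL}. The role played below by the convex hull of $\E$ has analogues in topological dynamics \cite{DMP} and in bootstrap percolation \cite{BSU}.

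\begin{prop}\label{prop:half-circle}
The origin is not in the convex hull of $\E$.
\end{prop}

\begin{proof}
Suppose it is. By Carath\'eodory's theorem, one of the following holds:
\begin{enumerate}
\item[(a)] $\E$ contains $u_1,u_2,u_3$, with the origin in the interior of their convex hull;
\item[(b)] $\E$ contains two opposite vectors $u_1,u_2$.
\end{enumerate}
Let $L\geq10$. In case (a), let $\Pi$ be the triangle $\{x:x\cdot u_i\leq L\text{ for all }i\}$. In case (b), let $\Pi$ be the rectangle $\{x:|x\cdot u_1|\leq L,\ |x\cdot u_1^\perp|\leq L'\}$, with $L'\geq L$. The sides contained in the lines $x\cdot u_i=L$ are called the \emph{main sides}.

Let $P$ be the perimeter of $\Pi$. Choose a lattice loop which follows $\partial\Pi$ at distance at most $2$, with at most $C$ steps per unit of length along each side, and whose area satisfies $|\mathcal A|\geq\mathrm{area}(\Pi)-CP$. Here $C$ is independent of $L$ and $L'$. Let $\Lambda$ be its set of vertices.

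Let $\Lambda'$ be the finite set of points $b\in\Z^2$ which are within distance $10$ of $\Pi$ and satisfy $b\cdot u_i>L+2$ for some $i$. The vertices which follow a main side are within distance $10$ of $\Lambda'$. In case (b), the other vertices are within distance $L+10$ of $\Lambda'$.

For $b\in\Lambda'$ and the corresponding $i$, we have $(a-b)\cdot u_i<0$ for all $a\in\Lambda$. Since $u_i\in\E$, there is a connected open neighborhood $Y_b\not\subset D$ of $0$ with $h^{a-b}(Y_b)\subset D$ for all $a\in\Lambda$. The open set
$$\Omega=\bigcup_{b\in\Lambda'}h^{-b}(Y_b)$$
is connected, because all its terms contain $0$, and $h^a(\Omega)\subset D$ for $a\in\Lambda$. For each $b\in\Lambda'$, choose $z_b\in\Omega$ with $h^b(z_b)\notin D$. A finite subset of a connected surface lies in an embedded disk. So there is a Jordan domain $Z\subset\Omega$ containing $0$ and all the $z_b$.

Set
$$\delta(d)=\min\{|h^e(z)|:z\in\Sph^2-D,\ e\in\Z^2,\ |e|\leq d\}>0.$$
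If $a\in\Lambda$ is within distance $d$ of $b\in\Lambda'$, then $\rad h^a(Z)\geq|h^{a-b}(h^b(z_b))|\geq\delta(d)$. We now apply lemma \ref{lemma:iso} to $Z$.

In case (a), we get $\mathrm{area}(\Pi)-CP\leq CP\,M(\delta(10))$. This is false for large $L$, since the area is quadratic in $L$ and $P$ is linear. In case (b), we get
$$4LL'-4C(L+L')\leq4CL'\,M(\delta(10))+4CL\,M(\delta(L+10)).$$
Dividing by $4L'$ and letting $L'$ tend to infinity gives $L\leq C+C\,M(\delta(10))$. This is again false for large $L$.
\end{proof}

\subsection{Proof of theorem \ref{theo:sink}}
By proposition \ref{prop:half-circle} and the compactness of $\E$, there are a unit vector $v$ and $\varepsilon>0$ such that $u\cdot v<-\varepsilon$ for every $u\in\E$.

For $\rho>0$, choose an open round disk $Z_\rho$ centered at $0$ such that $h^a(Z_\rho)\subset D$ whenever $|a|\leq\rho$. For $t\geq0$, let $B_{\rho,t}$ be the closed ball of $\R^2$ with center $tv$ and radius $\rho+\varepsilon t$.

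\medskip
\noindent\textbf{Claim.} For some $\rho$, we have $h^a(Z_\rho)\subset D$ for all $t\geq0$ and all $a\in B_{\rho,t}\cap\Z^2$.

\medskip
\noindent\textit{Proof of the claim.} Suppose not. For each $\rho$, there is a first time $t_\rho>0$ at which the ball contains a lattice point $b_\rho$ with $h^{b_\rho}(Z_\rho)\not\subset D$. No such point lies in the interior of the ball at that time. So $b_\rho$ is on the boundary; let $u_\rho$ be the outward unit normal there. The function
$$t\mapsto|b_\rho-tv|-\rho-\varepsilon t$$
is positive before $t_\rho$ and vanishes at $t_\rho$. Its derivative at $t_\rho$ is $-u_\rho\cdot v-\varepsilon$, hence $u_\rho\cdot v\geq-\varepsilon$.

Let $\rho$ tend to infinity along a sequence such that $u_\rho$ converges to some $u$. Let $E$ be a finite subset of $\{a\in\Z^2:a\cdot u<0\}$. The radii of the balls tend to infinity, so $b_\rho+E$ is in the interior of $B_{\rho,t_\rho}$ for large $\rho$. Then $Y=h^{b_\rho}(Z_\rho)$ satisfies $Y\not\subset D$ and $h^a(Y)\subset D$ for $a\in E$. Thus $u\in\E$ and $u\cdot v\geq-\varepsilon$, which is a contradiction. \qed

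\medskip
Fix such a $\rho$ and set $Z=Z_\rho$. The balls $B_{\rho,t}$ contain arbitrarily large lattice squares. Lemma \ref{lemma:iso}, applied to their boundaries, shows that some of the sets $h^a(Z)$ have arbitrarily small radius.

The set $S=\{a\in\Z^2:h^a(\overline Z)\subset Z\}$ is therefore a non-empty semigroup, and $\inf_{b\in S}\rad h^b(Z)=0$. Choose $s_1,\dots,s_k\in S$ which generate the same subgroup of $\Z^2$ as $S$, and set $a=s_1+\dots+s_k\in S$. Let $b\in S$, and write $b=\sum m_is_i$ with $m_i\in\Z$. For $m>\max m_i$ we have $ma-b\in S$, hence
$$h^{ma}(\overline Z)=h^b\big(h^{ma-b}(\overline Z)\big)\subset h^b(Z).$$
It follows that $\bigcap_{m\geq0}h^{ma}(\overline Z)=\{0\}$, so $0$ is a sink of $h^a$. \qed

\section{Linking functions and common fixed points}\label{section:linking}

Let $\mathcal P$ be the space of ordered pairs of distinct points of $\Sph^2$. It is a plane bundle over $\Sph^2$, so it is connected and simply connected. The functions $A_f$ and $A_g$ below are spherical versions of the classical angle cocycle of a disk homeomorphism (see \cite{GG}). They may be unbounded near the diagonal, whereas the function $c$ is continuous on the whole sphere.

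\subsection{The linking identity}

\begin{prop}\label{prop:linking}
Let $(f,g)\in\CC$. There are continuous functions $A_f,A_g:\mathcal P\to\R$ and $c:\Sph^2\to\R$ such that:
\begin{enumerate}
\item For every $(x,y)\in\mathcal P$,
\begin{equation}\label{eq:linking}
A_f(gx,gy)-A_f(x,y)-A_g(fx,fy)+A_g(x,y)=c(x)+c(y);
\end{equation}
\item For every common fixed point $p$, we have $\eu(p)=2c(p)$;
\item If $(f_k,g_k)$ tends to $(f,g)$ in $\CC$, the functions associated to $(f_k,g_k)$ can be chosen so that $c_k$ tends uniformly to $c$.
\end{enumerate}
\end{prop}

\noindent\textit{Proof of $(1)$.} View $\Sph^2$ as the set of complex lines of $\C^2$, and let $\Sph^3\to\Sph^2$ be the Hopf bundle. Since $f$ and $g$ have degree one, they lift to continuous maps $\hat f,\hat g:\Sph^3\to\Sph^3$ which commute with multiplication by unit complex numbers. Write $\sgn\zeta=\zeta/|\zeta|$. For $v,w\in\Sph^3$ above distinct points $x,y$, set
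$$\alpha_f(x,y)=\sgn\frac{\det(\hat fv,\hat fw)}{\det(v,w)}.$$
This does not depend on the choice of $v$ and $w$. As $\mathcal P$ is simply connected, $\alpha_f=e^{2\pi iA_f}$ for a continuous real function $A_f$. Define $\alpha_g$ and $A_g$ in the same way.

The maps $\hat f\hat g$ and $\hat g\hat f$ lift the same homeomorphism. So $\hat f\hat gv=e^{2\pi ic^0(x)}\hat g\hat fv$ for a continuous function $c^0:\Sph^2\to\R$. Computing $\det(\hat f\hat gv,\hat f\hat gw)/\det(v,w)$ in two ways gives
$$\alpha_f(gx,gy)\,\alpha_g(x,y)=e^{2\pi i(c^0(x)+c^0(y))}\,\alpha_g(fx,fy)\,\alpha_f(x,y).$$
Since $\mathcal P$ is connected, the left side of \eqref{eq:linking} equals $c^0(x)+c^0(y)+m$ for a constant integer $m$. We set $c=c^0+m/2$. \qed

\medskip
\noindent\textit{Proof of $(2)$.} The group $SU(2)$ preserves the determinant, so we may assume that $p=0$. Use the local section $s(z)=(z,1)/\sqrt{1+|z|^2}$. Near $0$, we have $\hat fs(z)=e^{2\pi ib_f(z)}s(fz)$ for a continuous real function $b_f$. Since $\sgn\det(s(z),s(0))=\sgn z$, on a small punctured disk we get
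$$A_f(z,0)=\theta(\tilde f\tilde z)-\theta(\tilde z)+b_f(z)+\text{constant},$$
where $\tilde z$ is any lift of $z$. The same holds for $g$. Thus \eqref{eq:linking} at $(z,0)$ reads
$$\theta(\tilde f\tilde g\tilde z)-\theta(\tilde g\tilde f\tilde z)+\big[b_f(gz)-b_f(z)-b_g(fz)+b_g(z)\big]=c(z)+c(0).$$
The first difference is $\eu(p)$, and the bracket tends to $0$ with $z$. \qed

\medskip
\noindent\textit{Proof of $(3)$.} For large $k$ and $v$ above $x$, let $\hat f_kv$ be the normalized orthogonal projection of $\hat fv$ to the complex line $f_k(x)$. This defines equivariant lifts $\hat f_k$ which tend uniformly to $\hat f$. Define $\hat g_k$ likewise. We can then choose $c^0_k$ tending uniformly to $c^0$.

The functions $\alpha_{f_k}$ tend to $\alpha_f$ uniformly on compact subsets of $\mathcal P$. Normalize $A_{f_k}$ so that it tends to $A_f$ at one point. By connectedness, the convergence is then uniform on compact subsets. Do the same for $A_{g_k}$. Evaluating the left side of \eqref{eq:linking} at one point shows that the integers $m_k$ tend to $m$. \qed

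\subsection{A criterion for common fixed points}
The compact set $\Fix(f)$ is invariant under $g$. For distinct $x,y\in\Fix(f)$, the two terms in $A_g$ cancel in \eqref{eq:linking}. Summing along the orbit of $(x,y)$, we get
\begin{equation}\label{eq:sum}
A_f(g^jx,g^jy)-A_f(x,y)=S_j(x)+S_j(y),\qquad\text{where }S_j(x)=\sum_{i=0}^{j-1}c(g^ix).
\end{equation}

\begin{lemma}\label{lemma:criterion}
Let $x\in\Fix(f)$. If the sequence $S_j(x)$ is unbounded, then the closure of the $g$-orbit of $x$ contains a common fixed point of $f$ and $g$.
\end{lemma}

\begin{proof}
We may assume that $gx\neq x$. Apply \eqref{eq:sum} with $y=gx$. Since $S_j(gx)-S_j(x)$ is bounded, the sequence $A_f(g^jx,g^{j+1}x)$ is unbounded. As $A_f$ is continuous on $\mathcal P$, a subsequence of $(g^jx,g^{j+1}x)$ converges to a point $(q,q)$ of the diagonal. Then $q\in\Fix(f)$ and $gq=q$.
\end{proof}

\section{Classification of the pairs with non-zero Euler number}\label{section:classification}

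Here we prove theorem \ref{theo:classification}. Let $p$ be a common fixed point of $(f,g)$ with $\eu(p)=n\neq0$. By theorem \ref{theo:sink}, $p$ is a sink of some $h=h^a$. Let $Z$ be a Jordan domain as in the definition of a sink, and let $W$ be the basin. Write $a=ma'$ with $m\geq1$ and $a'$ primitive. Choose $b\in\Z^2$ with $\det(a',b)=1$, and set $k=h^b$.

\medskip
\noindent\textbf{Claim 1.} The pair $(f,g)$ has a second common fixed point $q$.

\medskip
\noindent\textit{Proof of claim 1.} The map $h^{-1}$ sends the closed disk $\Sph^2-Z$ into itself, so it has a fixed point there. Moreover $p$ is the only fixed point of $h$ in $Z$. Hence $X=\Fix(h)-\{p\}$ is non-empty, compact and $k$-invariant.

Apply proposition \ref{prop:linking} to the pair $(h,k)$, for which $2c(p)=mn\neq0$. For $x\in X$, formula \eqref{eq:sum} gives
$$A_h(k^jx,p)-A_h(x,p)=S_j(x)+j\,c(p).$$
The left side is bounded, so $S_j(x)$ is unbounded. By lemma \ref{lemma:criterion}, $h$ and $k$ have a common fixed point $q\in X$. Since $N(h,k)\neq0$, their only common fixed points are $p$ and $q$. The maps $f$ and $g$ preserve the set $\{p,q\}$ and fix $p$, so they fix $q$. \qed

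\medskip
\noindent\textbf{Claim 2.} We have $W=\Sph^2-\{q\}$.

\medskip
\noindent\textit{Proof of claim 2.} Since $\eu(q)=-n\neq0$, the point $q$ is a sink of some element $h'$ of the action. Let $W'$ be its basin. The compact set $\Sph^2-(W\cup W')$ is invariant under $f$ and $g$, and contains neither $p$ nor $q$. By $(2)$ of lemma \ref{lemma:vanishing}, it is empty. So $\Sph^2-W$ is a compact $h'$-invariant subset of $W'$, which contains $q$. The iterates of $h'$ tend to $q$ uniformly on compact subsets of $W'$, hence $\Sph^2-W=\{q\}$. \qed

\medskip
\noindent\textit{End of the proof of theorem \ref{theo:classification}.} Take $p=0$ and $q=\infty$. The disks $h^j(Z)$, $j\in\Z$, are nested, shrink to $0$ and exhaust $\C$. So the group generated by $h$ acts properly and cocompactly on $\C^*$. It has finite index in the infinite cyclic group generated by $f_1=h^{a'}$, which therefore acts properly, freely and cocompactly too.

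The quotient $\C^*/\langle f_1\rangle$ is a closed surface whose fundamental group is free abelian on $T$ and a lift $\tilde f_1$ of $f_1$. Hence it is a torus, and there is a homeomorphism from it to $\C^*/\langle f_0\rangle$ which sends $T$ to $T$ and $\tilde f_1$ to $\tilde f_0$. This homeomorphism lifts to a homeomorphism $\phi$ of $\C^*$ which conjugates $f_1$ to $f_0$.

The map $\phi$ preserves the attracting end $0$ and acts trivially on $\pi_1(\C^*)$. So it extends to an orientation preserving homeomorphism of $\Sph^2$ fixing $0$. It conjugates $(f_1,k)$ to a pair $(f_0,G)$ with Euler number $n$ at $0$. By example B, this is a twist pair of degree $n$. \qed

\section{Connected components}\label{section:components}

Theorem \ref{theo:components} follows from the two propositions below. The first shows that each $\CC_n$ is open and closed, and the second that it is path connected for $n\geq1$. It is non-empty by example A.

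\subsection{The function $N$ is locally constant}

\begin{prop}
If $(f_k,g_k)$ tends to $(f,g)$ in $\CC$, then $N(f_k,g_k)=N(f,g)$ for all large $k$.
\end{prop}

\begin{proof}
Suppose not. Passing to a subsequence, we assume that $N(f_k,g_k)\neq N(f,g)$ for every $k$. Choose functions $c_k$ tending uniformly to $c$, as in proposition \ref{prop:linking}.

\medskip
\noindent\textbf{If infinitely many of the pairs have a common fixed point.} Choose such points $p_k$, and a subsequence along which they converge to some $p$. Then $p$ is a common fixed point of $f$ and $g$. The Euler numbers $2c_k(p_k)$ are integers and tend to $2c(p)=\eu(p)$. So they are eventually equal to $\eu(p)$, which is a contradiction.

\medskip
\noindent\textbf{If the pairs have no common fixed point for large $k$.} Then $N(f_k,g_k)=0$, so $N(f,g)\neq0$. By theorem \ref{theo:classification}, after applying one change of basis to all the pairs (and choosing $c_k$ and $c$ again), we may assume that $\Fix(f)$ consists of two points $p$ and $q$, both fixed by $g$. We have $c(p)=-c(q)\neq0$. Choose disjoint closed disks $U_p$ and $U_q$, neighborhoods of $p$ and $q$, on which $c$ does not vanish.

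The set $\Fix(f_k)$ is non-empty by the Lefschetz theorem. For large $k$, it is contained in any given neighborhood of $\{p,q\}$. Since $g_k$ preserves it and tends to $g$, for large $k$ the set $\Fix(f_k)$ is the union of the two $g_k$-invariant sets $\Fix(f_k)\cap U_p$ and $\Fix(f_k)\cap U_q$. On each of them, $c_k$ has constant sign and is bounded away from $0$. The sums of $c_k$ along the $g_k$-orbit of any point of $\Fix(f_k)$ are therefore unbounded. By lemma \ref{lemma:criterion}, $f_k$ and $g_k$ have a common fixed point, which is a contradiction.
\end{proof}

\subsection{Deformation to a spiral pair}

\begin{prop}
For $n\geq1$, every pair in $\CC_n$ is joined by a path in $\CC_n$ to a spiral pair of degree $n$. Hence $\CC_n$ is path connected.
\end{prop}

\begin{proof}
By theorem \ref{theo:classification}, the pair has two common fixed points, with Euler numbers $n$ and $-n$. Apply the theorem at the first one. A change of basis sends spiral pairs of degree $n$ to spiral pairs of degree $n$. Conjugate pairs are joined by a path, because $\Homeo_+(\Sph^2)$ is path connected. It is thus enough to treat a twist pair $(f_0,G)$ of degree $n$.

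The homeomorphism of $\R^2/\Z^2$ induced by $G$ is homotopic to the linear map $(r,\theta)\mapsto(r,\theta+nr)$. Homotopic homeomorphisms of the torus are isotopic (see Epstein \cite{Epstein}). Lift such an isotopy to a path $(\tilde G_t)_{t\in[0,1]}$ which starts at a lift of $G$. Every $\tilde G_t$ satisfies \eqref{eq:twist}, and changes $r$ by an amount bounded independently of $t$. So the induced homeomorphisms $G_t$ of the sphere depend continuously on $t$, and $(f_0,G_t)$ is a path of twist pairs of degree $n$. The map $\tilde G_1$ differs from the linear map by a translation, hence $(f_0,G_1)$ is a spiral pair.

By example A, the spiral pairs of degree $n$ form a path connected set. This completes the proof.
\end{proof}

\end{document}
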